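\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Proj}{\mathbf{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\title{Bulk Universality at Fixed Bandwidth\\ for non-Hermitian Band Pencils with Defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We establish Ginibre local eigenvalue statistics for a short-range non-Hermitian ensemble in every dimension $d\geq3$ and at every fixed bandwidth. The ensemble is the pencil $A-zB$ of two complex Gaussian band matrices with exponentially decaying variances, in which an arbitrarily small positive fraction of the rows is centred at random sites. Neither large bandwidth nor weak disorder is assumed. The result allows correlated entries and holds on all uniformly transient graphs of bounded degree. We also show that the product of a left and a right eigenvector is spread over a positive fraction of the volume. The proof uses no local law. It rests on an infrared bound for the kernel of $N-2$ rows, which we derive from the positivity of products of K\"ahler forms.
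\end{abstract}

\section{Introduction}
We ask whether Ginibre statistics survive when each row of a non-Hermitian random matrix has only a bounded number of sizeable entries, all lying close together in a finite-dimensional lattice. We work with the generalised eigenvalue problem $\det(A-\lambda B)=0$. Say that a row vector has law $\mc{N}(\Sigma)$ if it is distributed as $g\Sigma^{1/2}$, where $g$ has independent standard complex Gaussian entries.

\begin{definition}\label{def1}
Fix $\Delta,\kappa\geq1$ and $\epsilon\in(0,1]$. For each $N$ in an infinite set of integers, let $G_N$ be a connected graph on a set $V$ of $N$ vertices, with degrees at most $\Delta$. Let $0=\mu_1<\mu_2\leq\cdots\leq\mu_N$ be the eigenvalues of its combinatorial Laplacian $\mc{L}$. Let $\Sigma_x\in\C^{N\times N}$, $x\in V$, be deterministic positive definite matrices and let $x_1,\dots,x_N\in V$. Suppose that:
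\begin{enumerate}[label=(\alph*)]
\item the graphs are uniformly transient, in the sense that
\[\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{l:\,0<\mu_l<\delta}\frac1{\mu_l}=0;\]
\item $\Sigma_y\leq\kappa\Sigma_x$ whenever $x$ and $y$ are adjacent;
\item for some $n\geq\epsilon N$, the last $n$ of the sites $x_i$ are independent and uniform on $V$, while the others are deterministic and distinct.
\end{enumerate}
Given the sites, let $A,B\in\C^{N\times N}$ have $2N$ independent rows, the rows $A_i$ and $B_i$ having law $\mc{N}(\Sigma_{x_i})$. We call $A-zB$ a \emph{band pencil with defects}.
\end{definition}

The principal example is the torus $V=(\mathbb{Z}/L\mathbb{Z})^d$ with $d\geq3$. Here the eigenvalue of $\mc{L}$ at momentum $k$ is comparable to $|k|^2$, so the normalised sum in (a) is $O(\delta^{(d-2)/2})$. Index the columns by $V$ and, given the sites, take independent entries with variances
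\begin{align}
\E|A_{iy}|^2=\E|B_{iy}|^2=e^{-\dist(x_i,y)/W}.\label{eq:profile}
\end{align}
Then (b) holds with $\kappa=e^{1/W}$. The bandwidth $W$ may be any positive constant, however small, or any sequence bounded away from zero. The profiles $(1+W^2\mc{L})^{-1}_{xy}$ and $(1+\dist(x,y)/W)^{-a}$ with fixed $a>0$ are equally admissible. Condition (c) says that we start from ordinary band matrices, with one row centred at each site, and move $n$ of the rows to random sites. This creates no long-range coupling: each row is still concentrated near its own centre, and the spectrum of a pencil does not depend on the order of its rows. The only effect is that some sites carry no row and some carry several.

For a more general example, let $G_N$ satisfy (a), as do cubes in $\mathbb{Z}^d$ with $d\geq3$ and bounded degree expanders. Place the columns at arbitrary vertices $y_1,\dots,y_N$ and set $D_x=\diag(e^{-\dist(x,y_j)/2W})_j$. Then $\Sigma_x=D_xC_xD_x$ satisfies (b) for any Hermitian matrices $C_x$ with spectrum in a fixed compact subset of $(0,\infty)$. Thus no translation invariance is needed, and the entries of a row may be correlated.

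For dense matrices with independent entries, bulk universality was obtained by Tao--Vu \cite{TV} under four matching moments, and by Maltsev--Osman \cite{MO} for complex entries without this hypothesis. Osman \cite{Osm}, whose paper is our starting point, reached sparse complex matrices with $N^{\epsilon}$ nonzero entries per row. For pencils, the case $\Sigma_x=1$ is the spherical ensemble of Krishnapur \cite{Kri}, and universality for i.i.d.\ entries is due to Chafa\"i--Garc\'ia-Zelada--Xu \cite{CGX} and Vianna \cite{Via}. All of these models are of mean-field type. The closest result with spatial structure is that of Han \cite{Han}, who proves that one-dimensional Gaussian block band matrices have Ginibre statistics for $W\gg N^{1/2}$ and Poisson statistics for $W\ll N^{1/2}(\log N)^{-3/2}$; see also \cite{SS} for characteristic polynomials. In the Hermitian setting, bulk universality is known for bandwidths growing as a power of the volume \cite{YY,DYYY}, and for the Anderson model in $d\geq3$ with disorder decaying as a suitable power of the volume \cite{YaYi}. The latter paper grew out of a preprint of OpenAI on absolutely continuous spectrum at weak disorder. At bounded degree there is the result \cite{OAI} on random regular graphs, which have no finite-dimensional geometry. We know of no earlier proof of Ginibre statistics for a short-range finite-dimensional model whose bandwidth does not grow with the volume.

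Let $\mathrm{Gin}_\infty$ be the determinantal point process on $\C$ with kernel
\begin{align}
\frac1\pi e^{-\frac12(|\zeta|^2+|\zeta'|^2)+\zeta\overline{\zeta'}}.\label{eq:Gin}
\end{align}
Our main result is the following.

\begin{theorem}\label{thm1}
Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of a band pencil with defects. For every fixed $z\in\C$, the point process
\begin{align*}
\sum_{i=1}^N\delta_{\sqrt N(\lambda_i-z)/(1+|z|^2)}
\end{align*}
converges in law, in the vague topology, to $\mathrm{Gin}_\infty$ as $N\to\infty$.
\end{theorem}

The eigenvectors are extended as well. Choose an eigenvalue $\lambda$ uniformly at random, let $u$ and $v$ be left and right null vectors of $A-\lambda B$, and set
\begin{align}
p_i:=\frac{|u_i|^2\,v^*\Sigma_{x_i}v}{\sum_j|u_j|^2\,v^*\Sigma_{x_j}v}.\label{eq:p}
\end{align}
For the profile \eqref{eq:profile}, $p_i$ is proportional to the mass of $u$ at row $i$ times the mass of $v$ near $x_i$. Like the eigenvalues, these weights are unchanged by a rescaling of the rows and columns of the ensemble.

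\begin{theorem}\label{thm2}
For a band pencil with defects there is a constant $C$, independent of $N$, such that
\begin{align}
\E\sum_{i=1}^Np_i\log(Np_i)\leq C.\label{eq:entropy}
\end{align}
In particular, $\E\max_{|I|\leq\delta N}\sum_{i\in I}p_i\leq(C+\log2)/\log(1/\delta)$ for all $\delta\in(0,1)$.
\end{theorem}

Let us be clear about the scope of these theorems. They concern Gaussian pencils rather than $X-z$, the convergence comes with no rate, and condition (b) excludes compactly supported profiles. They say nothing about the ensemble without defects, which is expected to be localised when $W$ is small. What they show is that any positive density of defects forces Ginibre statistics, whatever the value of $W$. That a local imbalance between rows and columns can change the zero-energy behaviour of a chiral system is familiar in physics; see for instance \cite{Ost}.

As in \cite{Osm}, we pass through an intermediate result for matrices with a Gaussian mean-field component. There the component has full rank and small variance. Here it consists of $m$ rows, where $m$ tends to infinity arbitrarily slowly. To state the result we view rows as linear functionals. For a subspace $S\subset\C^N$ with orthogonal projection $P_S$, write
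\begin{align*}
|r|_S:=|rP_S|,\qquad\cos_S(r,r'):=\frac{|rP_Sr'^*|}{|r|_S|r'|_S},\qquad\sin_S^2:=1-\cos_S^2.
\end{align*}

\begin{theorem}\label{thm3}
Let $m\to\infty$ with $m/N\to0$, and put $M=N-m$. Let $\Sigma^{(1)},\dots,\Sigma^{(M)}$ be positive definite, possibly random, and let $\Sigma^{(i)}=1$ for $i>M$. Given these matrices, let $A_i,B_i\sim\mc{N}(\Sigma^{(i)})$ be independent. Let $(i,j)$ be an independent, uniformly chosen pair of distinct elements of $[M]$, and set
\begin{align*}
K:=\bigcap_{l\in[M]}\ker A_l,\qquad K_{ij}:=\bigcap_{l\in[M]\setminus\{i,j\}}\ker A_l.
\end{align*}
Let $\Gamma$ be the Gram matrix of the four unit vectors $rP_{K_{ij}}/|r|_{K_{ij}}$, $r=A_i,B_i,A_j,B_j$. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item the random variables $1/\det\Gamma$ are tight;
\item $\cos_K(B_i,B_j)\to0$ in probability.
\end{enumerate}
Then the eigenvalues of $A-zB$, multiplied by $\sqrt N$, converge in law to $\mathrm{Gin}_\infty$.
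\end{theorem}

No comparison of resolvents is needed to remove the $m$ special rows. A band pencil with defects already has many sites that carry $m$ rows, and planting one more such site changes the law of the spectrum by $o(1)$ in total variation.

It remains to verify (i) and (ii), and this is where the geometry enters. Put $F_x(v):=\log v^*\Sigma_xv$, and $F_\rho:=\sum_x\rho(x)F_x$ for a probability measure $\rho$ on $V$. The difference of two such functions is a smooth function on the projective space $\Proj(\C^N)$. A \emph{row of type $\rho$} is a row with law $\sum_x\rho(x)\mc{N}(\Sigma_x)$, and $\nu$ denotes the uniform measure on $V$. For a two-dimensional subspace $\Pi\subset\C^N$ and smooth real functions $\phi,\psi$, let
\begin{align}
\mc{D}_\Pi(\phi,\psi):=\frac{\ii}{2\pi}\int_{\Proj(\Pi)}\partial\phi\wedge\bar\partial\psi,\qquad\mc{D}_\Pi(\phi):=\mc{D}_\Pi(\phi,\phi),\label{eq:D}
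\end{align}
be the Dirichlet form of the Riemann sphere $\Proj(\Pi)$. Finally, for $h:V\to\mathbb{R}$ with zero sum, let $\mc{R}(h):=\langle h,\mc{L}^{-1}h\rangle$. Thus $\mc{R}(\delta_x-\delta_y)$ is the effective resistance between $x$ and $y$.

\begin{theorem}[Infrared bound]\label{thm4}
Let $G_N$ and $\Sigma_x$ be as in Definition \ref{def1}, where only condition (b) is assumed. Let $\Pi$ be the common kernel of $N-2$ independent rows of arbitrary types, at least $k$ of which have type $\nu$. Then for all probability measures $\rho,\rho'$ on $V$,
\begin{align}
\E\,\mc{D}_\Pi(F_\rho-F_{\rho'})\leq\frac{\Delta\kappa^2N}{k+1}\,\mc{R}(\rho-\rho').\label{eq:IR}
\end{align}
\end{theorem}

By \eqref{eq:explicitD} below, $\mc{D}_\Pi(F_x-F_y)$ differs by at most $2$ from the oscillation of $F_x-F_y$ on $\Proj(\Pi)$. On the torus with $d\geq3$ and $k\geq\epsilon N$, the bound therefore says that the ratio of the sizes of two solutions of our $N-2$ equations is of the same order at $x$ and at $y$, however distant these sites are. In a localised phase it would vary exponentially. The estimate plays the role of the infrared bound of Fr\"ohlich--Simon--Spencer \cite{FSS} and of the resistance estimates of Disertori--Spencer--Zirnbauer \cite{DSZ}, but its proof needs neither reflection positivity nor an induction on scales.

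Section \ref{sec2} contains the proof of Theorem \ref{thm3}, and Section \ref{sec3} that of Theorem \ref{thm4}. In Section \ref{sec4} we deduce Theorems \ref{thm1} and \ref{thm2}. Two lemmas from Section \ref{sec2} are proved in the appendices.

\paragraph{Notation} We write $[n]=\{1,\dots,n\}$. The Euclidean, operator and Hilbert--Schmidt norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_2$. A standard Gaussian matrix has independent circular complex Gaussian entries with $\E|g|^2=1$. The letter $C$ denotes constants independent of $N$. Without a subscript, $\cos$ and $\sin$ refer to the angle between the complex lines spanned by two vectors. Restricting a row from $S$ to $S\cap\ker r'$ amounts to removing its component along $r'P_S$, so that
\begin{align}
|r|_{S\cap\ker r'}=|r|_S\sin_S(r,r').\label{eq:cut}
\end{align}

\section{Proof of Theorem \ref{thm3}}\label{sec2}
We condition on the first $M$ rows of the pencil. Their kernel is a holomorphic family of $m$-dimensional subspaces, and the eigenvalues are the zeros of an $m\times m$ Gaussian determinant built on this family. We will show that, on the microscopic scale, the velocity of the family has Hilbert--Schmidt norm close to one and operator norm close to zero. These two facts determine the limit.

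We use throughout that, for each $z\in\C$,
\begin{align}
(\wt A,\wt B):=\frac{(A-zB,\;B+\bar zA)}{\sqrt{1+|z|^2}}\quad\text{has the same law as }(A,B).\label{eq:rotation}
\end{align}
The first step upgrades condition (ii). We regard $\Gamma$ as a $2\times2$ block matrix, with one block for each of $i$ and $j$.

\begin{lemma}\label{lem:block}
The off-diagonal blocks of $\Gamma$ tend to zero in probability.
\end{lemma}
\begin{proof}
Call the four unit vectors $a,b,a',b'$. By the Schur complement formula, the $\{b,b'\}$ submatrix of $\Gamma^{-1}$ is the inverse of the Gram matrix of the components of $b$ and $b'$ orthogonal to $a$ and $a'$. Hence
\begin{align*}
\frac{|(\Gamma^{-1})_{bb'}|}{\sqrt{(\Gamma^{-1})_{bb}(\Gamma^{-1})_{b'b'}}}=\cos_K(B_i,B_j).
\end{align*}
Since $\Gamma\leq4$, we have $\|\Gamma^{-1}\|\leq64/\det\Gamma$. Conditions (i) and (ii) therefore give $(\Gamma^{-1})_{bb'}\to0$ in probability. Exchanging $A_i$ with $B_i$, or $A_j$ with $B_j$, preserves both the joint law and the space $K_{ij}$. So all entries of the off-diagonal blocks of $\Gamma^{-1}$ tend to zero in probability. Let $D$ be the block diagonal part of $\Gamma^{-1}$. Both $\Gamma^{-1}$ and $D$ are at least $1/4$, and thus $\|\Gamma-D^{-1}\|\leq16\|\Gamma^{-1}-D\|\to0$ in probability.
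\end{proof}

The next lemma explains why the limiting intensity does not depend on the covariances.

\begin{lemma}\label{lem:T}
Let $a,b$ be independent circular Gaussian vectors in $\C^k$, $k\geq2$, with a common covariance whose eigenvalues are $q_1\geq\cdots\geq q_k>0$. Put $\theta=1-q_1/\sum_lq_l$ and $T=\sin^2(a,b)|b|^2/|a|^2$. Then, with an absolute constant $C$,
\begin{align*}
\E T=1,\qquad\E T^{3/2}\leq C\theta^{-3/4},\qquad\E\sin(a,b)\leq C\theta^{1/2}.
\end{align*}
\end{lemma}
\begin{proof}
We may assume that $\sum_lq_l=1$ and $a_l=\sqrt{q_l}g_l$ with $g$ standard. Averaging first over $b$ and then integrating by parts in $a$, which is legitimate since $|a|^{-2}$ is locally integrable, we get
\begin{align*}
\E T=\sum_lq_l\E\left[\frac1{|a|^2}-\frac{|a_l|^2}{|a|^4}\right]=\sum_lq_l\E\frac{\partial}{\partial\bar a_l}\frac{\bar a_l}{|a|^2}=\sum_l\E\frac{|a_l|^2}{|a|^2}=1.
\end{align*}
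Write $|a|^2=Z_1+Z_2$, where $Z_1$ and $Z_2$ collect the odd and even indices. These variables are independent, with $\E Z_1\geq1/2$ and $\E Z_2\geq\theta/2$. Each $Z_l/\E Z_l$ is a convex combination of standard exponential variables, so $\E Z_l^{-3/4}\leq C(\E Z_l)^{-3/4}$ by Jensen's inequality. Hence
\[\E T^{3/2}\leq\E|b|^3\,\E(Z_1Z_2)^{-3/4}\leq C\theta^{-3/4}.\]
For the last bound we may assume $\theta\leq1/2$. The sine is a metric on lines, and so $\E\sin(a,b)\leq2\E\sin(a,e_1)\leq2(\theta/q_1)^{1/2}\E|g_1|^{-1}$.
\end{proof}

Let $A',B'$ be the $M\times N$ matrices formed by the first $M$ rows, and define
\begin{align}
X:=A'^*(A'A'^*)^{-1}B'P_K.\label{eq:X}
\end{align}

\begin{lemma}\label{lem:X}
We have $\E\bigl|N^{-1}\|X\|_2^2-1\bigr|\to0$ and $N^{-1}\E\|X\|^2\to0$.
\end{lemma}
\begin{proof}
Let $K_l$ be the common kernel of the rows of $A'$ other than $A_l$. The $l$-th column $\xi_l$ of $A'^*(A'A'^*)^{-1}$ is the vector in $K_l\ominus K$ with $A_l\xi_l=1$. Thus
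\begin{align*}
X=\sum_{l\in[M]}X_l,\qquad X_l:=\xi_lB_lP_K,\qquad T_l:=\|X_l\|_2^2=\frac{|B_l|_K^2}{|A_l|_{K_l}^2}.
\end{align*}
By \eqref{eq:cut}, $T_l$ is the variable $T$ of Lemma \ref{lem:T} for the restrictions of $A_l,B_l$ to $K_l$. In particular $\E T_l=1$.

For the random pair $(i,j)$, let $T_i'$ and $T_j'$ be the variable $T$ for the restrictions to $K_{ij}$ of $A_i,B_i$ and of $A_j,B_j$ respectively. Given $(i,j)$, $K_{ij}$ and the covariances, they are independent with mean one. In the notation of the proof of Lemma \ref{lem:block},
\begin{align*}
\frac{T_i}{T_i'}=\frac{\dist(b,\operatorname{span}\{a,a'\})^2}{\sin^2(a,a')\sin^2(a,b)}.
\end{align*}
This is a continuous function of the positive definite matrix $\Gamma$, equal to one when $\Gamma$ is block diagonal. Moreover, $\xi_i,\xi_j$ is the basis of the plane $K_{ij}\ominus K$ dual to $A_i,A_j$, so that $\cos(\xi_i,\xi_j)=\cos(a,a')$. By (i) and Lemma \ref{lem:block},
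\begin{align}
T_i/T_i'\to1,\qquad T_j/T_j'\to1,\qquad\cos(\xi_i,\xi_j)\to0\qquad\text{in probability}.\label{eq:decouple}
\end{align}

Let $\theta$ be the parameter of Lemma \ref{lem:T} that belongs to $T_i'$. Since $\det\Gamma\leq\sin^2(a,b)$, the last bound in that lemma gives
\[\Prob(\theta\leq\delta)\leq\Prob(\det\Gamma\leq\delta^{1/2})+C\delta^{1/4}.\]
Hence $1/\theta$ is tight. For fixed $t\geq1$ put $\hat T_l=\min(T_l,t)$. By \eqref{eq:decouple} and Lemma \ref{lem:T},
\begin{align*}
\tau(t):=\limsup_{N}(1-\E\hat T_i)=\limsup_N\E(T_i'-t)_+\leq\limsup_N\E\min(1,Ct^{-1/2}\theta^{-3/4}),
\end{align*}
and therefore $\tau(t)\to0$ as $t\to\infty$.

Set $\hat X_l=(\hat T_l/T_l)^{1/2}X_l$ and $\hat X=\sum_l\hat X_l$. Multiplying the rows $B_l$ by independent uniform phases preserves the joint law, and multiplies $X_l$ and $\hat X_l$ by the same phases. Averaging over the phases, we find $\E\|X\|_2^2=M$, $\E\|\hat X\|_2^2=M\E\hat T_i$ and
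\begin{align}
\E\|X-\hat X\|_2^2&\leq M(1-\E\hat T_i),\label{eq:trunc}\\
\E\|\hat X\|_2^4&\leq Mt^2+M^2\E\,\hat T_i\hat T_j\bigl[1+\cos^2(\xi_i,\xi_j)\cos_K^2(B_i,B_j)\bigr],\label{eq:HS4}\\
\E\tr(\hat X^*\hat X)^2&\leq Mt^2+M^2\E\,\hat T_i\hat T_j\bigl[\cos^2(\xi_i,\xi_j)+\cos_K^2(B_i,B_j)\bigr].\label{eq:S4}
\end{align}
By \eqref{eq:decouple} and $\E T_i'T_j'=1$ we have $\limsup_N\E\hat T_i\hat T_j\leq1$. So \eqref{eq:HS4} gives
\[\limsup_N\E\bigl(N^{-1}\|\hat X\|_2^2-1\bigr)^2\leq2\tau(t),\]
while \eqref{eq:S4}, \eqref{eq:decouple} and (ii) give $\E\|\hat X\|^4=o(N^2)$. We pass from $\hat X$ to $X$ using \eqref{eq:trunc} and let $t\to\infty$.
\end{proof}

Let $\mc{K}(\zeta)$ be a holomorphic family of $m$-dimensional subspaces of a finite-dimensional Hilbert space. Its \emph{velocity}, or second fundamental form, is the linear map $\beta(\zeta):\mc{K}(\zeta)\to\mc{K}(\zeta)^\perp$ such that $\beta v=(1-P_{\mc{K}})v'$ for every holomorphic section $v$. The following two lemmas concern deterministic sequences indexed by $N$, with $m\to\infty$. They are proved in Appendices \ref{appA} and \ref{appB}.

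\begin{lemma}\label{lem:frame}
Suppose that the families $\mc{K}(\zeta)$ are defined on $\C$ and that, for every $R$,
\begin{align}
\int_{|\zeta|<R}\Bigl(\bigl|\|\beta(\zeta)\|_2^2-1\bigr|+\|\beta(\zeta)\|^2\Bigr)\diff^2\zeta\to0.\label{eq:L1}
\end{align}
Then for every $R$ and all large $N$, the space $\mc{K}(\zeta)$ is, for $|\zeta|<R$, the graph of a linear map $Y(\zeta):\mc{K}(0)\to\mc{K}(0)^\perp$ depending holomorphically on $\zeta$. With $Y_1=Y'(0)$ we have
\begin{align}
Y(0)=0,\qquad\sup_{|\zeta|<R}\|Y(\zeta)-\zeta Y_1\|_2\to0,\qquad\|Y_1\|_2\to1,\qquad\|Y_1\|\to0.\label{eq:Y}
\end{align}
\end{lemma}

\begin{lemma}\label{lem:det}
Let $Y(\zeta)$ be holomorphic $m'\times m$ matrices on the disc $|\zeta|<R$ that satisfy \eqref{eq:Y}, where $m'$ is arbitrary. Let $g_0$ and $g_1$ be independent standard Gaussian matrices of sizes $m\times m$ and $m\times m'$. Then the zeros of $\det(g_0+g_1Y(\zeta))$ converge in law to the restriction of $\mathrm{Gin}_\infty$ to the disc.
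\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm3}]
The $M\times N$ matrices of rank less than $M$ form a variety of codimension $m+1\geq2$, which the line $A'-zB'$ almost surely misses. With $z=\zeta/\sqrt N$, the spaces
\begin{align*}
\mc{K}(\zeta):=\{(v,-zv):(A'-zB')v=0\}\subset\C^{2N}
\end{align*}
therefore form a holomorphic family on $\C$. Let $g$ be the $m\times2N$ matrix consisting of the last $m$ rows of $(A,B)$. It is standard Gaussian and independent of $\mc{K}$. Completing a local holomorphic frame of $\ker(A'-zB')$ to a frame of $\C^N$ puts $A-zB$ in block triangular form. This shows that the zeros of $\det(A-zB)$, with multiplicity, are those of the determinant of $g|_{\mc{K}(\zeta)}$ in any holomorphic frame.

We compute the velocity at a fixed $\zeta$. Let $\wt X$ be given by \eqref{eq:X} for the pair \eqref{eq:rotation}. Differentiating $(A'-zB')v(z)=0$ in $z$ shows that the component of $v'(z)$ orthogonal to the kernel is $(1+|z|^2)^{-1}\wt Xv$. The component of $(0,-1)$ orthogonal to $(1,-z)$ has length $(1+|z|^2)^{-1/2}$. It follows that $\beta(\zeta)^*\beta(\zeta)$ is unitarily equivalent to
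\begin{align*}
\frac{\wt X^*\wt X+1}{N(1+|z|^2)^2}\qquad\text{acting on }\ker(A'-zB').
\end{align*}
Since $\wt X$ has the law of $X$ and $m/N\to0$, Lemma \ref{lem:X} and Fubini's theorem show that the expectation of the integral in \eqref{eq:L1} tends to zero.

Realise all the ensembles on one probability space. Every subsequence has a further subsequence along which \eqref{eq:L1} holds almost surely for all $R$. We condition on $\mc{K}$ and apply Lemma \ref{lem:frame}, followed by Lemma \ref{lem:det} with $g_0=g|_{\mc{K}(0)}$ and $g_1=g|_{\mc{K}(0)^\perp}$. The conditional Laplace functionals converge almost surely to that of $\mathrm{Gin}_\infty$, and bounded convergence finishes the proof.
\end{proof}

\section{Infrared Bound}\label{sec3}
Let
\begin{align*}
\omega_\rho:=\frac{\ii}{2\pi}\partial\bar\partial F_\rho,\qquad\alpha_\phi:=\frac{\ii}{2\pi}\partial\phi\wedge\bar\partial\phi,
\end{align*}
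where $\phi$ is a smooth real function on $\Proj(\C^N)$. These are semipositive $(1,1)$-forms, and $\omega_x:=\omega_{\delta_x}$ is the Fubini--Study form of the inner product $\Sigma_x$. Inequalities between $(1,1)$-forms refer to the associated Hermitian forms on tangent vectors.

We need Crofton's formula (see e.g.\ \cite{SZ}). Let $S\subset\C^N$ be a subspace, let $r_1,\dots,r_k$ be independent rows of types $\rho_1,\dots,\rho_k$ with $k<\dim S$, and let $\eta$ be a smooth form of the appropriate degree. Then
\begin{align}
\E\int_{\Proj(S\cap\ker r_1\cap\cdots\cap\ker r_k)}\eta=\int_{\Proj(S)}\eta\wedge\omega_{\rho_1}\wedge\cdots\wedge\omega_{\rho_k}.\label{eq:crofton}
\end{align}
Indeed, for a single row $r\sim\mc{N}(\Sigma_x)$, the Poincar\'e--Lelong formula expresses the current of integration over $\{rv=0\}$ as $\omega_x+\frac{\ii}{2\pi}\partial\bar\partial\log(|rv|^2/v^*\Sigma_xv)$, and the logarithm has constant expectation. The general case follows by averaging over $x$ and treating the rows one at a time. Taking $\eta=1$, we see that a product of $\dim S-1$ forms $\omega_{\rho_l}$ has total mass one on $\Proj(S)$.

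\subsection{Proof of Theorem \ref{thm4}}
The first ingredient is a Lipschitz bound that does not depend on the dimension.

\begin{lemma}\label{lem:lip}
If $\rho$ is supported within graph distance $l$ of $x$, then $\alpha_{F_\rho-F_x}\leq\kappa^{2l}\omega_x$.
\end{lemma}
\begin{proof}
By convexity it suffices to take $\rho=\delta_y$. After a linear change of coordinates we have $\Sigma_x=1$, and then $\kappa^{-l}\leq\Sigma_y\leq\kappa^l$ by (b). A tangent vector at a unit vector $v$ is represented by some $\xi\perp v$, on which the Hermitian form $\partial\bar\partial F_x$ takes the value $|\xi|^2$. By the Cauchy--Schwarz inequality,
\begin{equation*}
|\partial(F_y-F_x)(\xi)|^2=\frac{|v^*\Sigma_y\xi|^2}{(v^*\Sigma_yv)^2}\leq\frac{\xi^*\Sigma_y\xi}{v^*\Sigma_yv}\leq\kappa^{2l}|\xi|^2.\qedhere
\end{equation*}
\end{proof}

The second is that $k$ rows of the same type improve a Lipschitz bound by a factor of $k+1$.

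\begin{lemma}\label{lem:gain}
Let $\Pi$ be the common kernel of $N-2$ independent rows of arbitrary types, at least $k$ of which have type $\rho$. If $\alpha_\phi\leq b\,\omega_\rho$ for a constant $b>0$, then $\E\,\mc{D}_\Pi(\phi)\leq b/(k+1)$.
\end{lemma}
\begin{proof}
Put $\alpha=\alpha_\phi/b$ and $\omega'=\omega_\rho-\alpha\geq0$. Since $\partial\phi\wedge\partial\phi=0$, we have $\alpha\wedge\alpha=0$, and hence
\begin{align*}
\omega_\rho^{k+1}=(\omega')^{k+1}+(k+1)\,\alpha\wedge\omega_\rho^k.
\end{align*}
Let $\Theta$ be the product of the forms associated with the other $N-2-k$ rows. A top-degree product of semipositive $(1,1)$-forms is nonnegative. By \eqref{eq:crofton},
\begin{equation*}
\frac{k+1}{b}\,\E\,\mc{D}_\Pi(\phi)=(k+1)\int\alpha\wedge\omega_\rho^k\wedge\Theta\leq\int\omega_\rho^{k+1}\wedge\Theta=1.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
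We may assume that $h:=\rho-\rho'\neq0$. Let $\phi=F_\rho-F_{\rho'}$. Fix $v\neq0$ and $\xi\in\C^N$, and let $f(x)=\partial F_x(\xi)$, the derivative being taken at $v$. Since $h$ has zero sum,
\begin{align*}
|\partial\phi(\xi)|^2=\Bigl|\sum_xh(x)f(x)\Bigr|^2\leq\mc{R}(h)\langle f,\mc{L}f\rangle=\mc{R}(h)\sum_{\text{edges }\{x,y\}}|\partial(F_y-F_x)(\xi)|^2.
\end{align*}
Applying Lemma \ref{lem:lip} to each edge gives
\[\alpha_\phi\leq\mc{R}(h)\Delta\kappa^2\sum_x\omega_x=\mc{R}(h)\Delta\kappa^2N\,\omega_\nu.\]
The theorem now follows from Lemma \ref{lem:gain}.
\end{proof}

\subsection{Angles and Dirichlet Energy}
By Stokes' theorem,
\begin{align}
\mc{D}_\Pi(\phi,F_\rho-F_{\rho'})=\int_{\Proj(\Pi)}\phi\,(\omega_{\rho'}-\omega_\rho).\label{eq:stokes}
\end{align}
This leads to an exact formula for the angles that appear in Theorem \ref{thm3}.

\begin{lemma}\label{lem:angle}
Fix $o\in V$ and suppose that $\Sigma_o=1$. Let $S$ be a subspace of dimension $k\geq2$, and let $r,r'$ be independent rows of types $\rho,\rho'$. Let $\Pi$ be the intersection of $S$ with the kernels of $k-2$ independent rows of type $\delta_o$. Then
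\begin{align*}
-\E\log\sin_S^2(r,r')=\E\,\mc{D}_\Pi(F_\rho-F_o,F_{\rho'}-F_o)+\frac1{k-1}.
\end{align*}
\end{lemma}
\begin{proof}
Let $\phi=F_\rho-F_o$. By \eqref{eq:stokes} and \eqref{eq:crofton}, the expected Dirichlet form equals $\E\phi(v)-\E\phi(v')$. Here the line of $v$ is cut out of $S$ by $k-1$ rows of type $\delta_o$, and that of $v'$ is cut out by $r'$ and $k-2$ rows of type $\delta_o$. We may thus take $v$ and $v'$ to be uniform unit vectors in $S$ and $S\cap\ker r'$.

On unit vectors, $\phi(v)$ equals $\E_r\log|rv|^2$ up to an additive constant. If $v$ is a uniform unit vector in a space $S'$ of dimension $l$, then $|rv|^2/|r|_{S'}^2$ has the $\mathrm{Beta}(1,l-1)$ law (and equals one if $l=1$), so
\[\E_v\log|rv|^2=\log|r|_{S'}^2-\sum_{a=1}^{l-1}\frac1a.\]
We apply this with $l=k$ and $l=k-1$, subtract, and use \eqref{eq:cut}.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec4}
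Condition (a) implies that
\begin{align}
\frac1N\sum_{x\in V}\mc{R}(\delta_x-\nu)=\frac1N\sum_{l\geq2}\frac1{\mu_l}\leq C.\label{eq:meanR}
\end{align}
Since $\mc{R}^{1/2}$ is a norm, it follows that
\begin{align}
\E\,\mc{R}(\delta_x-\delta_y)\leq C\label{eq:pairR}
\end{align}
for any two random vertices $x,y$ whose marginal laws are bounded by a constant multiple of $\nu$. By (c), the site of a uniformly chosen row has this property.

\begin{proof}[Proof of Theorem \ref{thm1}]
The eigenvalues $w$ of the pair \eqref{eq:rotation} are related to those of $(A,B)$ by
\[\frac{\lambda-z}{1+|z|^2}=\frac{w}{1-\bar zw}.\]
The maps $\zeta\mapsto\zeta/(1-\bar z\zeta/\sqrt N)$ and their inverses tend to the identity locally uniformly, so we may assume that $z=0$. Let $m=\lfloor\log\log N\rfloor$ and $M=N-m$.

\paragraph{Planting a site with $m$ rows}
Choose a uniform $m$-element subset $I$ of the $n$ randomly placed rows and an independent uniform vertex $o$, and reset $x_l=o$ for all $l\in I$. The new law of the sites has density
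\begin{align*}
\Lambda=\binom nm^{-1}\sum_IN^{m-1}\mathbf{1}\{x_l\text{ is the same for all }l\in I\}
\end{align*}
with respect to the old one. Under the old law, the product of the terms indexed by $I$ and $J$ has expectation $1$ if $I\cap J=\emptyset$, and $N^{k-1}$ if $|I\cap J|=k\geq1$. Two independent uniform subsets share $k$ elements with probability at most $\binom mk(m/n)^k$. Therefore
\begin{align*}
\E(\Lambda-1)^2\leq\frac1N\sum_{k=2}^m\binom mk\Bigl(\frac m\epsilon\Bigr)^k\leq\frac{(1+m/\epsilon)^m}{N}\to0.
\end{align*}
It thus suffices to prove the theorem under the new law. Reordering the rows, we may take $I$ to consist of the last $m$ rows. The first $M$ sites are then independent of $o$, and $n-m$ of them are independent and uniform.

We multiply $A$ and $B$ on the right by $\Sigma_o^{-1/2}$. This preserves the eigenvalues and condition (b), and lets us assume that $\Sigma_o=1$ once $o$ is given. We are now in the setting of Theorem \ref{thm3}, and we check its two hypotheses.

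\paragraph{Condition (i)}
Condition on $o$, $i$, $j$, $x_i$ and $x_j$. Write $(r_1,r_2,r_3,r_4)=(A_i,B_i,A_j,B_j)$ and $S_k=K_{ij}\cap\bigcap_{l<k}\ker r_l$. Gram--Schmidt orthogonalisation and \eqref{eq:cut} give
\begin{align*}
-\log\det\Gamma=-\sum_{1\leq k<l\leq4}\log\sin^2_{S_k}(r_k,r_l).
\end{align*}
In each term, $r_k$, $r_l$ and $S_k$ are independent, $\dim S_k\geq m\geq2$, and $S_k$ is the common kernel of independent rows of which at least $n-m-2\geq\epsilon N/2$ have type $\nu$. We apply Lemma \ref{lem:angle} conditionally on $S_k$, then the inequality $2\mc{D}_\Pi(\phi,\psi)\leq\mc{D}_\Pi(\phi)+\mc{D}_\Pi(\psi)$, and then Theorem \ref{thm4}. This bounds the conditional expectation of each of the six terms by
\begin{align*}
1+C\mc{R}(\delta_{x_i}-\delta_o)+C\mc{R}(\delta_{x_j}-\delta_o).
\end{align*}
By \eqref{eq:pairR}, the nonnegative variable $-\log\det\Gamma$ has bounded expectation. This proves (i).

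\paragraph{Condition (ii)}
For $x,y\in V$, let $c(x,y)\in[0,1]$ be the expectation, given $K$ and $o$, of $\cos_K^2(r,r')$, where $r,r'$ are new independent rows of types $\delta_x,\delta_y$. Since $\cos^2\leq-\log\sin^2$, Lemma \ref{lem:angle} gives
\begin{align}
\frac1{N^2}\sum_{x,y}\E\,c(x,y)\leq\E\,\mc{D}_\Pi(F_\nu-F_o)+\frac1{m-1}.\label{eq:cbar}
\end{align}
Given $o$, the plane $\Pi$ is the common kernel of $N-2$ independent rows, which include $n-m$ rows of type $\nu$ and $m-2$ rows of type $\delta_o$.

Fix $k\in\mathbb{N}$ and let $\rho_o=(1-\mc{L}/2\Delta)^k\delta_o$. This is a probability measure supported within distance $k$ of $o$. We split
\[F_\nu-F_o=(F_{\rho_o}-F_o)+(F_\nu-F_{\rho_o}).\]
The energy of the first part is controlled by the rows of type $\delta_o$, through Lemmas \ref{lem:lip} and \ref{lem:gain}. That of the second is controlled by the rows of type $\nu$, through Theorem \ref{thm4}. Averaging over $o$, we obtain
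\begin{align*}
\E\,\mc{D}_\Pi(F_\nu-F_o)\leq\frac{2\kappa^{2k}}{m-1}+\frac CN\sum_{o\in V}\mc{R}(\rho_o-\nu)=\frac{2\kappa^{2k}}{m-1}+\frac CN\sum_{l\geq2}\frac{(1-\mu_l/2\Delta)^{2k}}{\mu_l},
\end{align*}
with $C$ independent of $k$. Let $N\to\infty$ and then $k\to\infty$. Since $\mu_l\leq2\Delta$, condition (a) shows that the right-hand side tends to zero. Hence so does the left-hand side of \eqref{eq:cbar}.

Let $n_x$ be the number of $l\in[M]$ with $x_l=x$. By (c) we have $\E n_x^4\leq C$. Given $A$, the sites and $(i,j)$, the rows $B_i,B_j$ are independent and of types $\delta_{x_i},\delta_{x_j}$. By the Cauchy--Schwarz inequality and $c^2\leq c$,
\begin{align*}
\E\cos_K^2(B_i,B_j)\leq\frac{1}{M(M-1)}\sum_{x,y}\E\,n_xn_yc(x,y)\leq C\Bigl(\frac1{N^2}\sum_{x,y}\E\,c(x,y)\Bigr)^{1/2}\to0.
\end{align*}
This proves (ii), and Theorem \ref{thm3} applies.
\end{proof}

The proof of Theorem \ref{thm2} describes the pencil at an eigenvalue by conditioning a single Gaussian row. Related row-resampling identities are used in \cite{Han}.

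\begin{proof}[Proof of Theorem \ref{thm2}]
Condition on the sites. Equip $\C^{N\times N}$ with the norm $|Z|_*^2=\sum_iZ_i\Sigma_{x_i}^{-1}Z_i^*$, for which $A$ and $B$ are independent standard Gaussian vectors. The projective line through them is uniformly distributed. Almost surely it meets the hypersurface $\{\det Z=0\}$ transversally, in $N$ matrices of rank $N-1$. By the Crofton formula for hypersurfaces \cite{How}, the mean counting measure of the intersection is proportional to the Fubini--Study volume. Thus the law of $A-\lambda B$, up to scalar multiples, is proportional to the Gaussian surface measure
\begin{align*}
\diff\gamma=\pi^{1-N^2}e^{-|Z|_*^2}\diff\mc{H}^{2N^2-2}(Z)\qquad\text{on }\{\det Z=0\},
\end{align*}
where $\mc{H}$ denotes Hausdorff measure.

At a matrix with null vectors $u$ and $v$, the differential of the determinant is proportional to $Z'\mapsto uZ'v$. So $p_i$ is the squared length of the component of the unit normal in row $i$. Consequently $p_i$ is also the Jacobian of the projection of the hypersurface onto the other rows. By the coarea formula, $p_i\diff\gamma$ is a probability measure. Under it the rows $Z_l$, $l\neq i$, are independent with laws $\mc{N}(\Sigma_{x_l})$, and $Z_i$ has law $\mc{N}(\Sigma_{x_i})$ conditioned on $Z_iv=0$, where $v$ spans the kernel of the other rows. Denote its expectation by $\E_i$. As $\sum_ip_i=1$, the mass of $\gamma$ is $N$. The inequality of arithmetic and geometric means now gives
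\begin{align}
\E\sum_ip_i\log(Np_i)=\frac1N\sum_i\E_i\log(Np_i)\leq\frac1{N^2}\sum_{i\neq j}\E_i\log\frac{p_i}{p_j}.\label{eq:amgm}
\end{align}

Fix $i\neq j$ and condition on the common kernel $\Pi$ of the remaining rows. Choose coordinates on $\Pi$ in which the forms $\Sigma_{x_j}$ and $\Sigma_{x_i}$ restrict to $1$ and $Q$. Under $\E_i$, the null vector $v$ of $Z_j|_\Pi$ can be taken to be a uniform unit vector in $\C^2$. Let $\xi$ be a unit vector orthogonal to it. The variable $|Z_j\xi|^2$ has the $\mathrm{Gamma}(2)$ law, and given $v$ the variable $|Z_i\xi|^2$ is exponential with mean $\det Q/v^*Qv$. The identity $uZ\xi=0$ gives
\[\frac{p_i}{p_j}=\frac{|Z_j\xi|^2}{|Z_i\xi|^2}\,v^*Qv.\]
The mean logarithms of the $\mathrm{Gamma}(2)$ and standard exponential laws differ by one, so
\begin{align*}
\E_i\Bigl[\log\frac{p_i}{p_j}\Bigm|\Pi\Bigr]=1+2\E_v\log v^*Qv-\log\det Q.
\end{align*}
On the other hand, \eqref{eq:stokes} and the identity $v^*Q^{-1}v=\xi^*Q\xi/\det Q$ give
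\begin{align}
\mc{D}_\Pi(F_{x_i}-F_{x_j})=\E_v\log v^*Qv+\E_v\log v^*Q^{-1}v=2\E_v\log v^*Qv-\log\det Q.\label{eq:explicitD}
\end{align}
Hence $\E_i\log(p_i/p_j)=1+\E\,\mc{D}_\Pi(F_{x_i}-F_{x_j})$. After averaging over the sites other than $x_i$ and $x_j$, Theorem \ref{thm4} bounds this by $1+C\mc{R}(\delta_{x_i}-\delta_{x_j})$. Together with \eqref{eq:amgm} and \eqref{eq:pairR}, this proves \eqref{eq:entropy}. The last assertion follows from the log-sum inequality, which gives $\log(1/\delta)\sum_{i\in I}p_i\leq\log2+\sum_ip_i\log(Np_i)$ whenever $|I|\leq\delta N$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:frame}}\label{appA}
We work on the disc $D=\{|\zeta|<2R\}$. The first part of the proof is an approximate form of Calabi's rigidity argument (see \cite{Sod}). Let $\Phi(\zeta)$ be a holomorphic frame of $\mc{K}(\zeta)$ on $D$, and let $w(\zeta)$ be the exterior product of its columns. Then $|w|^2=\det\Phi^*\Phi$ and
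\begin{align*}
\partial_\zeta\partial_{\bar\zeta}\log|w|^2=\tr\bigl[(\Phi^*\Phi)^{-1}\Phi'^*(1-P_{\mc{K}})\Phi'\bigr]=\|\beta\|_2^2.
\end{align*}
So $\log|w|^2-|\zeta|^2$ is the sum of a harmonic function and the logarithmic potential of a density that tends to zero in $L^1(D)$. Multiplying $w$ by a zero-free holomorphic function removes the harmonic part. We may therefore assume that $\log|w|^2\to|\zeta|^2$ in $L^1(D)$.

By subharmonicity, $|w|$ is locally bounded uniformly in $N$. The holomorphic functions $(\zeta,\zeta')\mapsto w(\overline{\zeta'})^*w(\zeta)$ thus form a normal family on $D\times D$. Any limit point equals $e^{\zeta\zeta'}$ on the set $\zeta'=\bar\zeta$, and hence everywhere. It follows that, locally uniformly in $D$,
\begin{align*}
\frac{|w(0)^*w(\zeta)|^2}{|w(0)|^2|w(\zeta)|^2}\to e^{-|\zeta|^2}.
\end{align*}
The left-hand side is the squared modulus of the determinant of the orthogonal projection $\mc{K}(\zeta)\to\mc{K}(0)$. On any smaller disc, and for large $N$, the space $\mc{K}(\zeta)$ is therefore the graph of a holomorphic $Y(\zeta)$, with $Y(0)=0$ and
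\begin{align}
\det(1+Y^*Y)\to e^{|\zeta|^2}\label{eq:detY}
\end{align}
uniformly. In particular $\|Y\|_2$ is locally bounded uniformly in $N$.

For a unit vector $v\in\mc{K}(0)$, the section $v+Yv$ has length at most $(1+\|Y\|^2)^{1/2}$. Its derivative $Y'v\in\mc{K}(0)^\perp$ lies at distance at least $(1+\|Y\|^2)^{-1/2}|Y'v|$ from the graph. Hence $\|Y'\|\leq(1+\|Y\|^2)\|\beta\|$. By \eqref{eq:L1} and the mean value property of $Y'$, both $\|Y'\|$ and $\|Y\|$ tend to zero locally uniformly. In particular $\|Y_1\|\to0$. Since $\log\det(1+Y^*Y)=\|Y\|_2^2(1+O(\|Y\|^2))$, we deduce from \eqref{eq:detY} that $\|Y(\zeta)\|_2^2\to|\zeta|^2$ locally uniformly.

Write $Y=\sum_{l\geq1}Y_l\zeta^l$. Averaging over circles gives
\[\sum_{l\geq1}r^{2l-2}\|Y_l\|_2^2\to1\qquad\text{for every }r\in(0,2R).\]
Subtracting the same relation at radius $r/2$, we find that $\sum_{l\geq2}r^{2l}\|Y_l\|_2^2\to0$, and so $\|Y_1\|_2\to1$. The remaining assertion of \eqref{eq:Y} follows from the Cauchy--Schwarz inequality with $r=3R/2$.\qed

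\section{Proof of Lemma \ref{lem:det}}\label{appB}
We show that the limit does not depend on $Y$ and then identify it in the case of the spherical ensemble. The limit in \cite{Via} is identified in the same way.

Let $s_1\leq\cdots\leq s_m$ be the singular values of $g_0$. Put $\sigma_a=1/(\sqrt m\,s_a)$ and $\tau_k=\sum_{a>k}\sigma_a^2$. The variable $ms_1^2$ is standard exponential \cite{Ede}, so $\sigma_1$ is tight. Let $\wt g$ be $g_0$ with $k\geq1$ rows removed. Each diagonal entry of $(\wt g\wt g^*)^{-1}$ is the reciprocal of a $\mathrm{Gamma}(k+1)$ variable, and so by interlacing
\begin{align}
\E\tau_k\leq\frac1m\E\tr(\wt g\wt g^*)^{-1}=\frac{m-k}{mk}\leq\frac1k.\label{eq:tau}
\end{align}
By the singular value decomposition and unitary invariance, the function $\det(g_0+g_1Y(\zeta))/\det g_0$ has the law of
\begin{align*}
f(\zeta)=\det\bigl(1+\diag(\sigma)H(\zeta)\bigr)=\sum_{I\subset[m]}\sigma_I\det H_{II}(\zeta),\qquad H(\zeta):=\sqrt m\,g_1Y(\zeta)U.
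\end{align*}
Here $U$ is Haar unitary, $\sigma$, $U$ and $g_1$ are independent, and $\sigma_I=\prod_{a\in I}\sigma_a$. Let $f_k$ be the part of the sum with $I\subset[k]$.

Given $\sigma$, the terms of the sum are orthogonal, as one sees by multiplying the rows of $g_1$ by independent phases. Let $e_l$ denote the $l$-th elementary symmetric function of the eigenvalues. For $|I|=l$, averaging over $g_1$ and $U$ and using Maclaurin's inequality gives
\begin{align*}
\E|\det H_{II}|^2=l!\,m^l\,\E\det(U^*Y^*YU)_{II}=l!\,m^l\binom ml^{-1}e_l(Y^*Y)\leq l!\,\|Y\|_2^{2l}.
\end{align*}
For large $N$ we have $\|Y\|_2^2\leq y:=R^2+1$ on the disc. Writing $l!=\int_0^\infty t^le^{-t}\diff t$, we obtain
\begin{align*}
\E\bigl[|f(\zeta)-f_k(\zeta)|^2\bigm|\sigma\bigr]\leq\tau_k\int_0^\infty ty\,e^{-t}\prod_{a=1}^m(1+ty\sigma_a^2)\diff t.
\end{align*}
On the event $\{\sigma_1\leq b,\ y\tau_{k_0}\leq1/2\}$, the integral is at most $\int_0^\infty ty\,e^{-t/2}(1+tyb^2)^{k_0}\diff t<\infty$. By choosing $b$ and $k_0$ large, we can make the probability of this event arbitrarily close to one, uniformly in $m$. By \eqref{eq:tau} and Cauchy's formula, for every $r<R$ and $\delta>0$,
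\begin{align}
\lim_{k\to\infty}\limsup_{N\to\infty}\Prob\Bigl(\sup_{|\zeta|\leq r}|f-f_k|>\delta\Bigr)=0.\label{eq:approx}
\end{align}

Now fix $k$ and let $H_1=\sqrt m\,g_1Y_1U$. Each entry of $H(\zeta)-\zeta H_1$ has second moment $\|Y(\zeta)-\zeta Y_1\|_2^2$, and so tends to zero locally uniformly in probability. Given $U$, the rows of $H_1$ are independent with law $\mc{N}(mU^*Y_1^*Y_1U)$. This covariance matrix has mean $\|Y_1\|_2^2$ times the identity, and each of its entries has variance at most
\[2\tr(Y_1^*Y_1)^2\leq2\|Y_1\|^2\|Y_1\|_2^2\to0.\]
Hence the upper left $k\times k$ corner of $H(\zeta)$ converges in law to $\zeta$ times a standard Gaussian matrix.

Given any subsequence, pass to a further one along which $(\sigma_1,\dots,\sigma_k)$ converges in law for every $k$. Then each $f_k$ converges in law to a limit that does not depend on $Y$. By \eqref{eq:approx} the same is true of $f$, in the complete separable space of holomorphic functions on the disc. The limit equals one at the origin, so by Hurwitz's theorem the zeros of $f$ converge in law, to a limit that does not depend on $Y$.

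Finally, take $Y(\zeta)=\zeta m^{-1/2}1_m$, which satisfies \eqref{eq:Y}. By \cite[Theorem 3]{Kri}, the zeros of $\det(g_0+\zeta m^{-1/2}g_1)$ form a determinantal process with kernel
\begin{align*}
\frac{(1+\zeta\overline{\zeta'}/m)^{m-1}}{\pi(1+|\zeta|^2/m)^{(m+1)/2}(1+|\zeta'|^2/m)^{(m+1)/2}}.
\end{align*}
This converges locally uniformly to \eqref{eq:Gin}, which implies convergence in law to $\mathrm{Gin}_\infty$ \cite[Proposition 3.10]{ST}.\qed

\end{document}
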